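\documentclass[oneside,12pt]{amsart}

\usepackage{amsmath, amssymb}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\title[On Waring's problem over local fields]{On Waring's problem for the integers of a non-Archimedean local field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\mathcal O_F$ be the ring of integers of a non-Archimedean local field, and $k$ a positive integer. We prove that every sum of $k$-th powers in $\mathcal O_F$ is a sum of at most $Ck$ of them, where $C$ is an absolute constant. This order of growth is best possible. It is the one found by Hardy and Littlewood for $\mathbb Z_p$, and it replaces Ramanujam's bound $8k^5$ for arbitrary $p$-adic fields. The proof treats all ramification indices at once, by passing to a problem about Teichm\"uller representatives of power series in characteristic $p$. As an application, $k^2+O(k)$ summands suffice in the easier Waring problem for the integers of any number field.
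\end{abstract}

\maketitle

\section*{Introduction}

Let $F$ be a non-Archimedean local field with ring of integers $\mathcal O_F$, and let $k$ be a positive integer. The sums of $k$-th powers form a subring of $\mathcal O_F$, often a proper one. Waring's problem for $\mathcal O_F$ asks for the least integer $g(\mathcal O_F,k)$ such that each element of that subring is a sum of $g(\mathcal O_F,k)$ $k$-th powers. In their study of the singular series, Hardy and Littlewood \cite{HL} showed that $g(\mathbb Z_p,k)\leq 4k$ for every prime $p$.

For other local fields the problem goes back to Siegel's extension of Waring's problem to number fields \cite{Si44,Si45}. His bounds depend on the degree of the field, and to remove that dependence one needs to bound $g(\mathcal O_F,k)$ in terms of $k$ alone. Birch \cite{Bi} did so with the bound $k^{16k^2}$, and Ramanujam \cite{Ram} with $8k^5$. The latter is the best bound valid for all $F$ that we know of. Much more precise results are available when $F$ is unramified over $\mathbb Q_p$, see Voloch \cite{Vo}. The difficult fields are those which are highly ramified, have a small residue field, and whose residue characteristic divides $k$ to a high power.

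In this paper we determine the true order of growth: we show that $g(\mathcal O_F,k)\leq Ck$ with an absolute constant $C$. We draw two consequences for an arbitrary number field. The first is that the congruences attached to Waring's problem can all be solved with $Ck$ variables. The second is that $k^2+Ck$ summands suffice when signs are allowed.

Our starting point is the observation underlying the theory of close local fields \cite{De,Ka}: if $F$ has residue field $\kappa$ of characteristic $p$, then $\mathcal O_F/p\mathcal O_F$ is a quotient of $\kappa[[t]]$. Now the class of $x^{p^n}$ modulo $p^{n+1}$ depends only on the class of $x$ modulo $p$. So all fields with residue field $\kappa$ are governed by a single problem, on sums of Teichm\"uller representatives in the truncated Witt rings of $\kappa[[t]]$. In the unramified case only the Witt vectors of $\kappa$ intervene, and that is the point of view of \cite{Vo}.

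We solve that problem in two steps. A weighted form of Hensel's lemma first produces an ideal of finite index whose elements are linear combinations of very few Teichm\"uller representatives. Counting generators of the quotient then already gives a bound of order $k\log 2k$. To remove the logarithm we use the group of principal units. Those close to $1$ behave almost additively, so that many of them can be merged into one variable. The remaining ones generate a small algebra, as we show by the device that Rankin \cite{Ran} used to count integers without large prime factors.

Here is how the paper is organized. The statements are in Section~\ref{s:results}. Section~\ref{s:setup} introduces the problem in characteristic $p$. We construct the ideal in Section~\ref{s:hensel} and study the quotient in Section~\ref{s:quotient}. In Section~\ref{s:transfer} we return to local fields and number fields, and prove the theorems.

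\subsection*{Notation}
Rings are commutative with $1$. For a ring $A$, we write $J_k(A)$ for the additive group generated by the $k$-th powers in $A$; it is a subring. Since $0$ is a $k$-th power, a sum of $s$ $k$-th powers is also a sum of $s+1$ of them. The constants implied by the symbols $O$ and $\ll$ are absolute, unless the contrary is stated.

We let $\kappa$ be a finite field with $p^f$ elements, and we write
\[ k=p^\tau m, \qquad p\nmid m. \]
We denote by $\Lambda$ the ring of integers of the unramified extension of $\mathbb Q_p$ with residue field $\kappa$, and by $\omega\colon\kappa\to\Lambda$ the Teichm\"uller map. The sums of $m$-th powers in $\kappa$ form a subfield $\kappa_0$, with $p^d$ elements say, and $\Lambda_0\subset\Lambda$ is the corresponding unramified ring. Finally $R=\kappa[[t]]$, and $U_c=1+t^cR$ for an integer $c\geq1$. Every element of $U_1$ is an $m$-th power in $R$.

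\section{The results}\label{s:results}

The main result holds for local fields of any characteristic.

\begin{theorem}\label{thm:local}
There is an absolute constant $C$ with the following property. Let $F$ be a non-Archimedean local field and $k$ a positive integer. Then every $a\in J_k(\mathcal O_F)$ can be written as
\[ a=x_1^k+\cdots+x_s^k, \qquad s\leq Ck, \]
with $x_1,\dots,x_s\in\mathcal O_F$ and $x_1$ a unit. One can also achieve $s\leq(12\tau+46)k$, where $p^\tau$ is the exact power of the residue characteristic dividing $k$.
\end{theorem}

Linear growth cannot be improved. If $k=2^\tau\geq4$, every $k$-th power in $\mathbb Z_2$ is $0$ or $1$ modulo $4k$, so $-1$ requires at least $4k-1$ summands.

The second result concerns number fields. Its part (b) is about the easier Waring problem, introduced by Wright \cite{Wr} for $\mathbb Z$ and studied by Stemmler \cite{St} for rings of algebraic integers.

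\begin{theorem}\label{thm:global}
Let $K$ be a number field with ring of integers $\mathcal O_K$, let $k\geq2$, and let $a\in J_k(\mathcal O_K)$.
\begin{enumerate}
\item[(a)] For every non-zero ideal $\mathfrak a$ of $\mathcal O_K$, the congruence
\[ a\equiv x_1^k+\cdots+x_s^k \pmod{\mathfrak a} \]
has a solution with $s\leq Ck$ and $x_1$ prime to $\mathfrak a$.
\item[(b)] One has $a=\pm x_1^k\pm\cdots\pm x_s^k$ with $x_i\in\mathcal O_K$ and $s\leq k^2+Ck$.
\end{enumerate}
\end{theorem}

\section{The setting in characteristic $p$}\label{s:setup}

In this section we reduce the count of summands to a count of terms in linear combinations, and we set up coordinates for the computations.

\subsection{Teichm\"uller representatives}
For $n\geq0$ we put
\[ S_n=\Lambda[[z]]/p^{n+1}\Lambda[[z]], \]
with the $z$-adic topology. We identify $\Lambda[[z]]/p\Lambda[[z]]$ with $R$ by sending $z$ to $t$. For $x\in R$ we choose a lift $\tilde x\in\Lambda[[z]]$ and define
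\[ [x]=[x]_n=\tilde x^{\,p^n}\in S_n. \]
This is independent of the lift, and the map $x\mapsto[x]$ is multiplicative and continuous. Let
\[ \mathcal P_n=\{[x^m]_n : x\in R\}, \]
which is the set of $p^nm$-th powers in $S_n$. Let $J_n$ be the additive group generated by $\mathcal P_n$. It is a ring.

We fix a basis $\zeta_1,\dots,\zeta_d$ of $\kappa_0$ over $\mathbb F_p$ consisting of $m$-th powers of elements of $\kappa$. The Teichm\"uller lift of any $m$-th power in $\kappa$ belongs to $\mathcal P_n$, and the $\omega(\zeta_r)$ form a basis of $\Lambda_0$ over $\mathbb Z_p$. Hence $J_n$ is a $\Lambda_0$-algebra.

We define $N_n$ to be the least integer such that every element of $J_n$ is a $\Lambda_0$-linear combination of $N_n$ elements of $\mathcal P_n$. Those elements may depend on the element being represented. We shall see in Proposition~\ref{prop:rank} that $N_n$ is finite.

\begin{proposition}\label{prop:layers}
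Every element of $J_\tau$ is a sum of at most
\[ k\,p^{d-f}\sum_{n=0}^{\tau}p^{-n}N_n \]
elements of $\mathcal P_\tau$.
\end{proposition}

\begin{proof}
Let $g$ be the least integer such that each element of $\kappa_0$ is a sum of $g$ $m$-th powers in $\kappa$, and let $H=(\kappa^\times)^m$. The non-zero sums of $r$ $m$-th powers form a union of cosets of $H$, which grows strictly with $r$ until it equals $\kappa_0^\times$. Therefore
\begin{equation}\label{eq:g}
g\leq[\kappa_0^\times:H]\leq m\,\frac{p^d-1}{p^f-1}\leq mp^{d-f}.
\end{equation}
Modulo $p\Lambda_0$, an element of $\Lambda_0$ is a sum of $g$ Teichm\"uller lifts of $m$-th powers. It follows that, modulo $pJ_n$, every element of $J_n$ is a sum of $gN_n$ elements of $\mathcal P_n$.

Let $\varphi$ be the endomorphism of $\Lambda[[z]]$ which is the Frobenius automorphism on $\Lambda$ and sends $z$ to $z^p$. Let $0\leq j\leq\tau$ and $n=\tau-j$. Since $\varphi^j(\tilde x)$ and $\tilde x^{\,p^j}$ both lift $x^{p^j}$, the image of $[x]_\tau$ in $S_n$ is $\varphi^j([x]_n)$.

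Take $a=\sum c_i[x_i^m]_\tau\in J_\tau$, with $c_i\in\mathbb Z$. Write $\sum c_i[x_i^m]_n$ as a sum of $gN_n$ elements of $\mathcal P_n$ plus an element of $pJ_n$, and apply $\varphi^j$. We get
\[ a\equiv b+pa' \pmod{p^{n+1}S_\tau}, \]
where $b$ is a sum of $gN_n$ elements of $\mathcal P_\tau$ and $a'\in J_\tau$. Thus $p^ja=p^jb+p^{j+1}a'$ in $S_\tau$, and $p^jb$ is a sum of $p^jgN_n$ elements of $\mathcal P_\tau$. We apply this for $j=0,1,\dots,\tau$ in turn. As $p^{\tau+1}=0$ in $S_\tau$, a total of $g\sum_np^{\tau-n}N_n$ summands is enough, and we conclude by \eqref{eq:g}.
\end{proof}

\subsection{Levels and weights}\label{ss:digits}
We now fix $n$. For $w\in p^{-n}\mathbb Z_{\geq0}$ we write $T^w=z^{p^nw}$, so that $T=T^1=[t]$. Each $y\in S_n$ has a unique expansion
\[ y=\sum_{j=0}^n\sum_w p^j\omega(y_{j,w})T^w, \qquad y_{j,w}\in\kappa. \]
We say that the pair $(j,w)$ has \emph{level} $j$ and \emph{weight} $w$, and we call $y_{j,w}$ the \emph{digit} of $y$ at $(j,w)$. The \emph{support} of $y$ is the set of pairs at which its digit is not zero.

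A set of pairs is \emph{stable} if, whenever it contains $(j,w)$ with $j<n$, it contains $(j+1,w)$. The elements supported in a stable set form a closed $\Lambda$-submodule of $S_n$, which is a product of cyclic modules, one for each weight. The product of two monomials $p^j\omega(\xi)T^w$ is again such a monomial: levels add and weights add, and the product vanishes if the level exceeds $n$. So, to check that a product is supported in a stable set, it is enough to add pairs from the supports of the factors. We use this freely.

We call $(j,w)$ \emph{admissible} if $p^jw\in\mathbb Z$. Admissible pairs form a stable set, closed under addition. The elements supported in it form a closed $\Lambda$-subalgebra $\mathcal W$ of $S_n$. (It is isomorphic to the ring of Witt vectors of length $n+1$ over $R$, but we shall not need that.)

\begin{lemma}\label{lem:digits}
\begin{enumerate}
\item[(a)] For every $x\in R$ we have $[x]\in\mathcal W$. Hence $J_n\subset\mathcal W$.
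\item[(b)] Let $c\geq1$, $\xi\in\kappa$, and $u\equiv1+\xi t^c\pmod{t^{c+1}}$. Every pair $(i,w)$ in the support of $[u]-1$ satisfies $p^iw\geq c$. For $0\leq i\leq n$, the digit of $[u]-1$ at $(i,c/p^i)$ is $\xi^{p^{n-i}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The derivative of $\tilde x^{\,p^n}$ in $\Lambda[[z]]$ is divisible by $p^n$. So if $\alpha$ is its coefficient of $z^{p^nw}$, then $w\alpha\in\Lambda$. This gives (a).

For (b), choose a lift $1+h$ of $u$ with $h\equiv\omega(\xi)z^c\pmod{z^{c+1}}$. Then
\[ [u]-1=\sum_{r=1}^{p^n}\frac{p^n}{r}\binom{p^n-1}{r-1}h^r, \qquad \binom{p^n-1}{r-1}\equiv(-1)^{r-1}\pmod p. \]
Write $r=p^er'$ with $p\nmid r'$. The $r$-th summand is supported on pairs with $i\geq n-e$ and $w\geq cr/p^n$, so that $p^iw\geq cr'$. The equality $p^iw=c$ forces $r=p^{n-i}$, and then the digit of that summand at $(i,w)$ is $\xi^r$. As the pairs with $p^iw>c$ form a stable set, (b) follows.
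\end{proof}

\section{A weighted Hensel lemma}\label{s:hensel}

We construct here an ideal of $\mathcal W$ whose elements are integral combinations of $O((n+1)^2)$ elements of $\mathcal P_n$. Each level will be assigned one variable. The filtration is chosen so that, to first order, a variable assigned to a low level acts on that level only.

\subsection{The filtration}
Put
\[ \delta=\min(d,n+1), \qquad \rho=n+1-\delta, \qquad \theta=\frac{3}{2(p-1)}. \]
Then $\theta<p$. Moreover, for any integers $i$ and $j$,
\begin{equation}\label{eq:min}
p^i(i-j-\theta)\geq-\theta p^j, \quad\text{with equality only if } i=j.
\end{equation}
Indeed, when $i$ is replaced by $i+1$, the left-hand side increases by $p^i\big((p-1)(i-j)+p-\frac32\big)$. This is negative for $i<j$ and positive for $i\geq j$.

We define a function on pairs by
\[
\nu(j,w)=\begin{cases}
p^j(j+w-\rho-\theta) & \text{if } j\leq\rho,\\
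p^jw-\theta p^\rho & \text{if } j\geq\rho.
\end{cases}
\]
The two formulas agree at $j=\rho$. The function $\nu$ is strictly increasing in $w$, and $\nu(j+1,w)>\nu(j,w)$ whenever $\nu(j,w)>0$.

For $\gamma>0$, let $\mathfrak h^\gamma$ (resp.\ $\mathfrak h^{\gamma+}$) be the set of elements of $\mathcal W$ supported on the pairs with $\nu\geq\gamma$ (resp.\ $\nu>\gamma$). Let $\mathfrak h$ be defined in the same way by the condition $\nu>0$. These are closed ideals of $\mathcal W$. Multiplication by $p$, or by an element supported in positive weights, sends $\mathfrak h^\gamma$ into $\mathfrak h^{\gamma+}$. In particular, taking digits identifies the group $\mathfrak h^\gamma/\mathfrak h^{\gamma+}$ with a sum of copies of $\kappa$, indexed by the admissible pairs with $\nu=\gamma$. There is at most one such pair at each level.

\subsection{}
Let $X=[1+t]-1\in J_n$.

\begin{proposition}\label{prop:hensel}
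Every element of $\mathfrak h$ has the form
\begin{equation}\label{eq:Phi}
\Phi(u,u')=\sum_{l=1}^{\rho}X^l([u_l]-1)+\sum_{r=1}^{\delta}[\zeta_r]([u'_r]-1),
\end{equation}
with all $u_l$ and $u'_r$ in $U_1$. Consequently $\mathfrak h\subset J_n$, and every element of $\mathfrak h$ is a $\mathbb Z$-linear combination of $(n+1)(n+2)$ elements of $\mathcal P_n$.
\end{proposition}

Before proving it, we compute the leading digits of the two kinds of summands.

\begin{lemma}\label{lem:leading}
Let $(j,w)$ be an admissible pair with $\nu(j,w)=\gamma>0$.
\begin{enumerate}
\item[(a)] Suppose $j<\rho$. Put $l=\rho-j$ and $c=\gamma+\theta p^j$. Then $c$ is a positive integer, and for $\xi\in\kappa$ we have
\[ X^l([1+\xi t^c]-1)\equiv p^j\omega\big(\xi^{p^{n-j}}\big)T^w \pmod{\mathfrak h^{\gamma+}}. \]
\item[(b)] Suppose $j\geq\rho$. Put $c=\gamma+\theta p^\rho$. Then $c$ is a positive integer, and for any $\eta_\rho,\dots,\eta_n\in\kappa$ there are $\x_1,\dots,\x_\delta\in\kappa$ such that
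\[ \sum_{r=1}^\delta[\zeta_r]([1+\xi_rt^c]-1)\equiv\sum_{i=\rho}^np^i\omega(\eta_i)T^{c/p^i} \pmod{\mathfrak h^{\gamma+}}. \]
Each summand on the left belongs to $\mathfrak h^\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have $c=p^j(w-l)$, which is an integer. Since $X\equiv T\pmod{pS_n}$, the binomial theorem shows that $X^l-T^l$ is supported on pairs $(a,w_1)$ with $a\geq1$ and $w_1\geq l-a$. Multiply a monomial of $X^l$ of level $a$ by a monomial of $[1+\xi t^c]-1$ of level $i$. By Lemma~\ref{lem:digits}, the product has level $i+a$ and weight
\[ w'\geq\max(l-a,0)+c/p^i. \]
We estimate $\nu'=\nu(i+a,w')$ in three cases.

If $i+a\leq\rho$, then \eqref{eq:min} gives
\[ \nu'\geq p^a\big(c+p^i(i-j-\theta)\big)\geq p^a\gamma. \]
So $\nu'>\gamma$, unless $a=0$, $i=j$ and $w'=l+c/p^j=w$. The exceptional product is the monomial in the statement.

If $i+a>\rho$ and $a\geq l$, then
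\[ \nu'\geq p^ac-\theta p^\rho\geq p^l(c-\theta p^j)=p^l\gamma>\gamma. \]

If $i+a>\rho$ and $a<l$, then $\nu'\geq p^{\rho+1}+c-\theta p^\rho>c>\gamma$. This proves (a).

(b) Here $c=p^jw$ is an integer. Let $(i,w')$ be in the support of $[1+\xi_rt^c]-1$. If $i<\rho$, then \eqref{eq:min} gives
\[ \nu(i,w')\geq c+p^i(i-\rho-\theta)>c-\theta p^\rho=\gamma. \]
If $i\geq\rho$, then $\nu(i,w')\geq\gamma$, with equality exactly when $w'=c/p^i$. So each summand lies in $\mathfrak h^\gamma$, and for $\rho\leq i\leq n$ the digit of the sum at $(i,c/p^i)$ is
\[ \sum_r\zeta_r^{p^n}\xi_r^{p^{n-i}}=\Big(\sum_r\zeta_r^{p^i}\xi_r\Big)^{p^{n-i}}. \]
The matrix $(\zeta_r^{p^i})$, with $\rho\leq i\leq n$ and $1\leq r\leq\delta$, is the Moore matrix of the elements $\zeta_r^{p^\rho}$. These are linearly independent over $\mathbb F_p$, so the matrix is invertible, and the digits can be prescribed at will.
\end{proof}

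\begin{proof}[Proof of Proposition~\ref{prop:hensel}]
The positive values of $\nu$ on admissible pairs form an increasing sequence tending to infinity. Let $y\in\mathfrak h$. We run through that sequence, starting with all $u_l$ and $u'_r$ equal to $1$.

Suppose that $y-\Phi(u,u')\in\mathfrak h^\gamma$. By Lemma~\ref{lem:leading}, this difference is congruent modulo $\mathfrak h^{\gamma+}$ to some $\Phi(v,v')$, all of whose summands lie in $\mathfrak h^\gamma$. Each $v_l$ and $v'_r$ is either $1$ or of the form $1+\xi t^c$ with $c>\gamma$. Now
\[ \Phi(uv,u'v')-\Phi(u,u')=\sum_l[u_l]X^l([v_l]-1)+\sum_r[u'_r][\zeta_r]([v'_r]-1). \]
The elements $[u_l]-1$ and $[u'_r]-1$ are supported in positive weights. So the right-hand side is congruent to $\Phi(v,v')$, and $y-\Phi(uv,u'v')\in\mathfrak h^{\gamma+}$.

The corrections tend to $1$ in $R$ as $\gamma\to\infty$. By continuity, the limit satisfies $\Phi(u,u')=y$.

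Finally, $X^l$ is a $\mathbb Z$-linear combination of $l+1$ elements of $\mathcal P_n$. So the number of elements of $\mathcal P_n$ occurring in \eqref{eq:Phi} is at most
\[ \sum_{l=1}^\rho2(l+1)+2\delta=\rho^2+\rho+2n+2\leq(n+1)(n+2). \qedhere \]
\end{proof}

\section{On the finite quotient}\label{s:quotient}

We give two estimates for $N_n$. The first is always valid and is strong when $f$ is large. The second applies when $n$ is large compared with $f$.

We use two elementary facts about a module generated by $r$ elements over a discrete valuation ring. Each of its submodules is generated by $r$ elements. Each of its generating sets contains a generating set with at most $r$ elements, by Nakayama's lemma.

\subsection{Counting generators}

\begin{proposition}\label{prop:rank}
With $\delta=\min(d,n+1)$, we have
\[ N_n\leq(n+1)(n+2)+6\,\frac fd\,\delta\,p^{n+1-\delta}. \]
\end{proposition}

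\begin{proof}
The $\Lambda$-module $\mathcal W/\mathfrak h$ is a sum of cyclic modules, one for each weight occurring in an admissible pair with $\nu\leq0$. For such a pair $(j,w)$, the integer $p^jw$ is at most $p^j(\rho-j+\theta)$ if $j\leq\rho$, and at most $\theta p^\rho$ if $j>\rho$. As $p\geq2$ and $\theta\leq3/2$, the number of these weights is at most
\[ 1+\sum_{j=0}^\rho p^j(\rho-j+\theta)+(\delta-1)\theta p^\rho\leq1+5p^\rho+\tfrac32(\delta-1)p^\rho\leq6\delta p^\rho. \]
Thus $\mathcal W/\mathfrak h$ is generated over $\Lambda_0$ by $6(f/d)\delta p^\rho$ elements. Its submodule $J_n/\mathfrak h$ is therefore generated by that many elements of $\mathcal P_n$. It remains to apply Proposition~\ref{prop:hensel}.
\end{proof}

\subsection{Principal units}

\begin{proposition}\label{prop:saving}
If $n>f^4$, then $N_n\ll p^n/n^2$.
\end{proposition}

For the proof we assume $n>f^4$, so in particular $n\geq2$. For $y\in\mathcal W$, let $v(y)$ be the minimum of $j+w$ on the support of $y$, with $v(0)=\infty$. Then
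\[ v(y+y')\geq\min(v(y),v(y')), \qquad v(yy')\geq v(y)+v(y'). \]
Put $\Theta=n+\theta$, and note that $p^\Theta\leq3p^n$. The ideal
\[ \mathfrak k=\{y\in\mathcal W : v(y)>\Theta\} \]
is contained in $\mathfrak h$. Indeed, suppose $j+w>n+\theta$. If $j\leq\rho$, it is clear that $\nu(j,w)>0$. If $j\geq\rho$, this follows from $w>\theta$.

By Lemma~\ref{lem:digits}, for $u\in U_c$ we have
\begin{equation}\label{eq:v}
v([u]-1)\geq\min_{i\geq0}\,(i+c/p^i)\geq\max(1,\log_pc).
\end{equation}
The bound $\log_pc$ comes from the inequality $p^x\geq x$, applied to $x=\log_pc-i$.

Put $D=n^4\geq16$ and $\lambda=\log_pD$. Let $\mathfrak b$ be the ideal of $J_n$ generated by the elements $[u]-1$ with $u\in U_D$. We treat $\mathfrak b$ and $J_n/\mathfrak b$ separately.

\begin{lemma}\label{lem:deep}
Modulo $\mathfrak k$, every element of $\mathfrak b$ is a $\mathbb Z$-linear combination of $O(p^n/n^2)$ elements of $\mathcal P_n$.
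\end{lemma}

\begin{proof}
For $r\geq0$, the additive group $\mathfrak b^r$ (with $\mathfrak b^0=J_n$) is generated by the products
\begin{equation}\label{eq:M}
M=[x^m]([u_1]-1)\cdots([u_r]-1), \qquad x\in R,\quad u_i\in U_D.
\end{equation}
Each of them is a $\mathbb Z$-linear combination of $2^r$ elements of $\mathcal P_n$. By \eqref{eq:v}, we have $\mathfrak b^{r+1}\subset\mathfrak k$ as soon as $(r+1)\lambda>\Theta$. So fix $r\geq0$ with $(r+1)\lambda\leq\Theta$.

We first bound the number of generators of the image of $\mathfrak b^r$ in $\mathcal W/\mathfrak k'$, where $\mathfrak k'=\{y\in\mathcal W : v(y)>\Theta-\lambda\}$. Expand \eqref{eq:M} into products of monomials. Such a product corresponds to admissible pairs $(j_0,w_0),\dots,(j_r,w_r)$, with $j_i+w_i\geq\lambda$ for $i\geq1$. If it is not in $\mathfrak k'$, then $\sum_i(j_i+w_i)\leq\Theta-\lambda$. In that case every $j_i$ is at most
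\[ e=\lfloor\Theta-\max(r,1)\lambda\rfloor\geq0. \]
The weight $\sum_iw_i$ then lies in $p^{-e}\mathbb Z\cap[0,\Theta]$, a set with at most $(\Theta+1)p^e$ elements. Each weight contributes a cyclic $\Lambda$-module to $\mathcal W/\mathfrak k'$. Hence the image of $\mathfrak b^r$ is generated, as a group, by products $M_1,\dots,M_{h_r}$ of the form \eqref{eq:M}, with
\[ h_r\leq f(\Theta+1)p^\Theta D^{-\max(r,1)}. \]

Next, $\mathfrak k'([u]-1)\subset\mathfrak k$ for $u\in U_D$. So, modulo $\mathfrak k$, the group $\mathfrak b^{r+1}$ is generated by the elements $M_a([u]-1)$ with $1\leq a\leq h_r$ and $u\in U_D$. For fixed $a$, the map
\[ U_D\to\mathfrak b^{r+1}/\mathfrak b^{r+2}, \qquad u\mapsto M_a([u]-1), \]
is a group homomorphism, because
\[ [uu']-1=([u]-1)+([u']-1)+([u]-1)([u']-1). \]
We can therefore merge all the terms with the same index $a$. Every element of $\mathfrak b^{r+1}$ is congruent modulo $\mathfrak b^{r+2}+\mathfrak k$ to
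\[ \sum_{a=1}^{h_r}M_a([u_a]-1) \]
for some $u_a\in U_D$. This is a combination of $2^{r+1}h_r$ elements of $\mathcal P_n$.

We apply this for $r=0,1,\dots$ in turn. Since $D\geq16$, the total number of elements of $\mathcal P_n$ used is at most
\[ f(\Theta+1)p^\Theta\sum_{r\geq0}2^{r+1}D^{-\max(r,1)}\leq\frac{8f(\Theta+1)p^\Theta}{D}\ll\frac{p^n}{n^2}. \qedhere \]
\end{proof}

\begin{lemma}\label{lem:shallow}
The $\Lambda_0$-module $J_n/(\mathfrak b+\mathfrak k)$ is generated by $O(p^n/n^2)$ elements of $\mathcal P_n$.
\end{lemma}

\begin{proof}
Let $\beta_1,\dots,\beta_f$ be a basis of $\kappa$ over $\mathbb F_p$. The finite group $U_1/U_D$ is generated by the elements $1+\beta_it^c$ with $1\leq c<D$. Hence $J_n/\mathfrak b$ is generated as a $\Lambda_0$-algebra by $T^m$ and the elements
\[ y_{i,c}=[1+\beta_it^c]-1, \qquad 1\leq i\leq f,\quad 1\leq c<D. \]
Attach to each of these generators $y$ a number $\mu_y$, equal to $1$ for $T^m$ and to $\max(1,\log_pc)$ for $y_{i,c}$. By \eqref{eq:v}, a monomial $\prod y^{e_y}$ lies in $\mathfrak k$ unless $\sum e_y\mu_y\leq\Theta$. The number $B$ of monomials satisfying that inequality is bounded by Rankin's device:
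\[ B\leq\sum_{(e_y)}p^{\frac78(\Theta-\sum e_y\mu_y)}=p^{7\Theta/8}\prod_y\big(1-p^{-7\mu_y/8}\big)^{-1}. \]
We have $p^{\mu_y}\geq2$ for all $y$, and $p^{\mu_y}\geq c$ for $y=y_{i,c}$. So the logarithm of the product is
\[ \ll1+f\sum_{c<D}c^{-7/8}\ll fD^{1/8}\leq n^{3/4}. \]
It follows that $B\leq p^n\,2^{-n/8}\exp(O(n^{3/4}))\ll p^n/n^2$. The module is generated by $B$ elements, and these can be chosen in its generating set $\mathcal P_n$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:saving}]
Let $y\in J_n$. By Lemmas~\ref{lem:shallow} and~\ref{lem:deep}, we can subtract from $y$ a $\Lambda_0$-linear combination of $O(p^n/n^2)$ elements of $\mathcal P_n$ and obtain an element of $\mathfrak k\subset\mathfrak h$. By Proposition~\ref{prop:hensel}, that element needs at most $(n+1)(n+2)\ll p^n/n^2$ more.
\end{proof}

\subsection{}
We can now solve Waring's problem in $S_\tau$.

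\begin{theorem}\label{thm:witt}
Every element of $J_k(S_\tau)$ is a sum of $s_0$ $k$-th powers, for an integer $s_0$ satisfying both $s_0\ll k$ and $s_0\leq(6\tau+22)k$.
\end{theorem}

\begin{proof}
Recall that $\mathcal P_\tau$ is the set of $k$-th powers in $S_\tau$. By Proposition~\ref{prop:layers} we may take $s_0\leq k\sum_{n=0}^\tau a_n$, where $a_n=p^{d-f-n}N_n$. Proposition~\ref{prop:rank} gives
\[ a_n\leq(n+1)(n+2)2^{-n}+b_n, \qquad b_n=6\Big(\frac fd\,p^{d-f}\Big)\big(\delta p^{1-\delta}\big). \]
Both factors in parentheses are at most $1$, because $r\leq2^{r-1}$ for every positive integer $r$. Also $\sum_{n\geq0}(n+1)(n+2)2^{-n}=16$. Hence $\sum_{n=0}^\tau a_n\leq16+6(\tau+1)$, which is the second bound.

For the first bound we split the range of $n$ into three parts.
\begin{enumerate}
\item If $n<d$, then $\delta=n+1$, and the sum of these $b_n$ is at most $6\sum_{n\geq0}(n+1)2^{-n}=24$.
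\item If $d\leq n\leq f^4$, then $\delta=d$ and $b_n=6fp^{1-f}$. The sum of these $b_n$ is at most $6f^52^{1-f}\ll1$.
\item If $n>f^4$, then $a_n\ll n^{-2}$ by Proposition~\ref{prop:saving}.
\end{enumerate}
So $\sum_{n\geq0}a_n\ll1$.
\end{proof}

\section{Transfer to local and global fields}\label{s:transfer}

\subsection{Local fields}
Let $F$ be a non-Archimedean local field with residue field $\kappa$. Sending $z$ to a uniformizer gives a surjection $\Lambda[[z]]\to\mathcal O_F$, in either characteristic. This is all that we use about $\mathcal O_F$.

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Let $A$ be any non-zero quotient ring of $\Lambda[[z]]$. It is a complete local ring with residue field $\kappa$. Put $J=J_k(A)$ and $I=J\cap p^{\tau+1}A$. Since $A/p^{\tau+1}A$ is a quotient of $S_\tau$, Theorem~\ref{thm:witt} shows that every element of $J/I$ is a sum of $s_0$ $k$-th powers.

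Define $P\in\mathbb Z[Y]$ by $(1+pY)^{p^\tau}=1+p^{\tau+1}P(Y)$. By induction on $\tau$, we have $P\equiv Y\pmod p$ if $p$ is odd or $\tau=0$, and $P\equiv Y+Y^2\pmod 2$ otherwise. By Hensel's lemma, $P(A)=A$ in the first case. In the second case, $P(A)$ is the inverse image of $\{\xi+\xi^2:\xi\in\kappa\}$, an additive subgroup of index $2$. Put $I_0=p^{\tau+1}P(A)$. The elements of $1+pA$ are $m$-th powers, so $1+I_0$ consists of $k$-th powers of units. In particular $I_0$ is a subgroup of $I$, of index at most $2$.

We claim that every element of $J/I_0$ is a sum of $2s_0+1$ $k$-th powers. As $J/I_0$ is a torsion group, each element is a sum of $k$-th powers. Suppose that a shortest such sum has at least $2s_0+2$ terms. Choose two disjoint blocks of $s_0+1$ terms, with sums $a_1$ and $a_2$. Write $a_i=b_i+\epsilon_i$, where $b_i$ is a sum of $s_0$ $k$-th powers and $\epsilon_i\in I/I_0$. One of $\epsilon_1$, $\epsilon_2$, $\epsilon_1+\epsilon_2$ is zero. So one block, or both, can be shortened without changing the sum. This contradiction proves the claim.

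Now let $a\in J$, and apply the claim to $a-1$. It shows that $a$ is the sum of an element of $1+I_0$ and of $2s_0+1$ $k$-th powers. This is a representation with $x_1$ a unit and $s=2s_0+2$. We have $s\ll k$ and $s\leq(12\tau+46)k$, as required.
\end{proof}

\subsection{Number fields}
For part (b) of Theorem~\ref{thm:global} we use the main conjecture in Vinogradov's mean value theorem, proved by Bourgain, Demeter and Guth \cite{BDG} and by Wooley \cite{Wo}. Let $V_{r,e}(N)$ be the number of solutions in integers $1\leq a_i,b_i\leq N$ of the system
\begin{equation}\label{eq:tarry}
a_1^j+\cdots+a_r^j=b_1^j+\cdots+b_r^j \qquad(1\leq j\leq e).
\end{equation}
The theorem states that $V_{r,e}(N)\ll_{r,e,\varepsilon}N^{r+\varepsilon}$ for every $\varepsilon>0$, provided that $r\leq e(e+1)/2$. The way we apply it is the one used for Tarry's problem in \cite{Wo}. The passage from a polynomial identity to a congruence is the classical one for the easier Waring problem \cite{Wr}.

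\begin{proof}[Proof of Theorem~\ref{thm:global}]
Part (a) follows from Theorem~\ref{thm:local}, applied at each prime dividing $\mathfrak a$, and from the Chinese remainder theorem.

For (b), put $r=(k-1)(k-2)/2+1$. We claim that there is an integer solution of \eqref{eq:tarry} for $e=k-2$ which is not a solution for $e=k-1$. This is clear if $k=2$. If $k\geq3$, the vector of the first $k-2$ power sums takes $O_k(N^{r-1})$ values. So the Cauchy--Schwarz inequality gives $V_{r,k-2}(N)\gg_kN^{r+1}$. On the other hand $V_{r,k-1}(N)\ll_kN^{r+1/2}$, and the claim follows on taking $N$ large.

Such a solution yields an identity
\[ \sum_{i=1}^r(x+a_i)^k-\sum_{i=1}^r(x+b_i)^k=\alpha x+\beta, \]
with $\alpha,\beta\in\mathbb Z$ and $\alpha\neq0$. By (a), we can write $a-\beta$ as a sum of at most $Ck$ $k$-th powers plus $\alpha x$, for some $x\in\mathcal O_K$. The identity then expresses $a$ with at most $2r+Ck\leq k^2+Ck$ summands.
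\end{proof}

\subsection{Remarks}
The proof of Theorem~\ref{thm:local} applies to every complete Noetherian local ring with finite residue field whose maximal ideal is generated by $p$ and one further element, since such a ring is a quotient of $\Lambda[[z]]$. This includes $\mathbb Z_p[[z]]$ and the monogenic orders in $p$-adic fields.

The constant $C$ is effective, but the value given by our proof is large, and for moderate $\tau$ the bound $(12\tau+46)k$ is the better one. The example after Theorem~\ref{thm:local} shows that $C\geq4$. We have not determined whether the bound $4k$ of Hardy and Littlewood itself holds for every local field.

\begin{thebibliography}{99}

\bibitem{Bi} B.~J. Birch, \emph{Waring's problem for $\mathfrak p$-adic number fields}, Acta Arith. \textbf{9} (1964), 169--176.

\bibitem{BDG} J.~Bourgain, C.~Demeter and L.~Guth, \emph{Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three}, Ann. of Math. (2) \textbf{184} (2016), 633--682.

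\bibitem{De} P.~Deligne, \emph{Les corps locaux de caract\'eristique $p$, limites de corps locaux de caract\'eristique $0$}, in Repr\'esentations des groupes r\'eductifs sur un corps local, Hermann, Paris, 1984, 119--157.

\bibitem{HL} G.~H. Hardy and J.~E. Littlewood, \emph{Some problems of `Partitio Numerorum': IV. The singular series in Waring's problem and the value of the number $G(k)$}, Math. Z. \textbf{12} (1922), 161--188.

\bibitem{Ka} D.~Kazhdan, \emph{Representations of groups over close local fields}, J. Analyse Math. \textbf{47} (1986), 175--179.

\bibitem{Ram} C.~P. Ramanujam, \emph{Sums of $m$-th powers in $p$-adic rings}, Mathematika \textbf{10} (1963), 137--146.

\bibitem{Ran} R.~A. Rankin, \emph{The difference between consecutive prime numbers}, J. London Math. Soc. \textbf{13} (1938), 242--247.

\bibitem{Si44} C.~L. Siegel, \emph{Generalization of Waring's problem to algebraic number fields}, Amer. J. Math. \textbf{66} (1944), 122--136.

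\bibitem{Si45} C.~L. Siegel, \emph{Sums of $m$th powers of algebraic integers}, Ann. of Math. (2) \textbf{46} (1945), 313--339.

\bibitem{St} R.~M. Stemmler, \emph{The easier Waring problem in algebraic number fields}, Acta Arith. \textbf{6} (1961), 447--468.

\bibitem{Vo} J.~F. Voloch, \emph{On the $p$-adic Waring's problem}, Acta Arith. \textbf{90} (1999), 91--95.

\bibitem{Wo} T.~D. Wooley, \emph{Nested efficient congruencing and relatives of Vinogradov's mean value theorem}, Proc. London Math. Soc. (3) \textbf{118} (2019), 942--1016.

\bibitem{Wr} E.~M. Wright, \emph{An easier Waring's problem}, J. London Math. Soc. \textbf{9} (1934), 267--272.

\end{thebibliography}

\end{document}
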